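\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newcommand\NN{\mathbb N}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\cA{\mathcal A}
\newcommand\cG{\mathcal G}
\newcommand\cM{\mathcal M}
\newcommand\fc{\mathfrak c}
\newcommand\norm[1]{\left\|#1\right\|}
\newcommand\abs[1]{\left|#1\right|}
\newcommand\set[1]{\left\{#1\right\}}
\DeclareMathOperator{\llog}{ll}
\DeclareMathOperator{\corr}{cor}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[The optimal Hardy--Littlewood maximal inequality]{The optimal Hardy--Littlewood maximal inequality on groups with rapid decay}
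\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a countable group with a length function whose spherical shells have size comparable to $r^dq^r$, and whose spherical shell correlations decay rapidly with polynomial parameter $b$. Fujiwara and Nevo proved that the Hardy--Littlewood maximal operator is then of weak type $L(\log L)^{2b}$. We find the best possible inequality for every pair $(b,d)$. It depends only on $\alpha=2b-d\ge0$. The operator is of weak type $(1,1)$ if $\alpha=0$, of weak type $L(\log\log L)^\alpha$ if $0<\alpha<1$, of weak type $L\log\log L/\log\log\log L$ if $\alpha=1$, and of weak type $L\log\log L$ if $\alpha>1$. Length functions on $\FF_2\times\ZZ^2$ show that none of these classes can be enlarged.

Word metrics behave better: when $d=0$, the loss with respect to weak type $(1,1)$ is smaller than every iterated logarithm, whatever the value of $b$.

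The method also gives the weak-type $(1,1)$ inequality for lattices in products of semisimple groups over local fields, with distance given by a norm of the Cartan projection, and for products of hyperbolic groups, with distance given by any monotone norm of the word lengths.
\end{abstract}

\maketitle

\section{Ball averages and maximal inequalities}

\subsection{Introduction}
Let $X$ be a countable set with counting measure, and let $D$ be a semi-metric on $X$ whose balls $B_r(x)=\set{y\,;\,D(x,y)<r}$ are finite. The principal example is a group $\Gamma$ with a length function $\cG$, that is, a proper, symmetric, subadditive function $\cG\ge0$ with $\cG(e)=0$. In that case $D(x,y)=\cG(x^{-1}y)$, and we write $B_r=B_r(e)$. The Hardy--Littlewood maximal operator is
\[
\cM f(x)=\sup_{r>0}\frac1{\abs{B_r(x)}}\sum_{y\in B_r(x)}\abs{f(y)}.
\]
Given $\Phi:(0,\infty)\to(0,\infty)$, we say that $\cM$ is of \emph{weak type $\Phi$} if there is a constant $C$ such that, for all $f$ and all $\eta>0$,
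\begin{equation}\label{weak}
\abs{\set{x\,;\,\cM f(x)>\eta}}\le C\sum_{x\,;\,\abs{f(x)}>\eta/2}\Phi\left(\frac{\abs{f(x)}}{\eta}\right).
\end{equation}
For $\Phi(t)=t$ this is equivalent to the weak-type $(1,1)$ inequality. Weak type $L(\log L)^c$ refers to $\Phi(t)=t\log^c(e+t)$, and similarly for iterated logarithms. This paper concerns the following problem.

\smallskip
{\bf The optimality problem for ball averages.} Given the growth of the balls and the decay of their correlations, what is the smallest $\Phi$ for which \eqref{weak} must hold?

\subsection{Evolution of the problem}
When the growth is exponential the classical covering arguments are unavailable. The results closest to ours are the following.

\smallskip
{\bf I. Symmetric spaces and trees.} Str\"omberg \cite{Str81} proved the weak-type $(1,1)$ inequality for Riemannian balls in symmetric spaces of non-compact type, working in horospherical coordinates. His method was adapted to harmonic $AN$ groups in \cite{ADY96} and to regular trees in \cite{CMS10}. For trees the inequality also follows from \cite{RT91}. Naor and Tao \cite{NT10} gave a proof for trees based on counting the pairs at a given distance in a product of two finite sets. Soria and Tradacete \cite[\S4]{ST19} turned it into a criterion for general graphs.

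\smallskip
{\bf II. Groups with rapid decay.} Fujiwara and Nevo \cite{FN25} developed the counting method for groups. Write $SS_r=\set{\gamma\,;\,r\le\cG(\gamma)<r+L}$ for the spherical shells of width $L$. Their two hypotheses, imposed for each sufficiently large $L$ and all $r\ge1$, are \emph{almost exact polynomial-exponential growth} with parameters $d\ge0$ and $q>1$,
\begin{equation}\label{shell-growth}
C^{-1}r^dq^r\le\abs{SS_r}\le Cr^dq^r,
\end{equation}
and \emph{rapid decay of spherical shell correlations} with parameter $b\ge0$,
\begin{equation}\label{shell-cor}
\abs{\set{(x,y)\in E\times F\,;\,x^{-1}y\in SS_r}}\le Cr^b\sqrt{\abs E\abs F\abs{SS_r}}
\end{equation}
for all finite $E,F\subset\Gamma$. Their main theorem \cite[Thm.~10]{FN25} concludes that $\cM$ is of weak type $L(\log L)^{2b}$. This gives weak type $(1,1)$ when $b=0$, which covers word metrics on hyperbolic groups. For their other examples they ask for the optimal result \cite[\S11.3]{FN25}.

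\smallskip
{\bf III. Solvable groups.} Growth conditions alone do not suffice. Fujiwara \cite{F26} showed that, for certain word metrics of purely exponential growth on the lamplighter group and on $BS(1,n)$, the operator $\cM$ is not of weak type $(p,p)$ for any finite $p$.

\subsection{Growth, correlations and expansion}
We solve the optimality problem under the hypotheses \eqref{shell-growth} and \eqref{shell-cor}. For $\alpha\ge0$, $h\in\NN=\set{1,2,\dots}$ and $t>0$, put
\[
\Theta_\alpha(h)=\frac{h}{\sum_{s=1}^hs^{-\alpha}},\qquad
\llog(t)=\lceil\log\log(e^e+t)\rceil,\qquad
\Phi_\alpha(t)=t\,\Theta_\alpha(\llog(t)).
\]
The function $\Theta_\alpha$ is non-decreasing, and $\Theta_\alpha(mh)\le m\Theta_\alpha(h)$ for $m\in\NN$. As $t\to\infty$,
\[
\Phi_\alpha(t)\asymp
\begin{cases}
t&\text{if }\alpha=0,\\
t\,(\log\log t)^\alpha&\text{if }0<\alpha<1,\\
t\,\log\log t/\log\log\log t&\text{if }\alpha=1,\\
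t\,\log\log t&\text{if }\alpha>1.
\end{cases}
\]
Our main results are as follows.
\begin{enumerate}
\item {\bf The maximal inequality} (Theorem \ref{main}). Conditions \eqref{shell-growth} and \eqref{shell-cor} force $2b\ge d$, and imply that $\cM$ is of weak type $\Phi_{2b-d}$.
\item {\bf Optimality} (Theorem \ref{sharp}). For every pair $(b,d)$ this is the best conclusion that the hypotheses allow. In particular, they guarantee weak type $(1,1)$ exactly when $2b=d$.
\item {\bf Word metrics} (Theorem \ref{word}). If $\cG$ is a word length and $d=0$, then for every $b$ the operator is of weak type $tA^{\log^*t}$ for some constant $A$. Here $\log^*t$ is the number of logarithms needed to bring $t$ down to at most $1$.
\end{enumerate}

The proof has two steps. First, a value $t$ of the function interacts seriously with only about $\log\log t$ consecutive radii. This refines the splitting into large and small values used in \cite{NT10} and \cite{FN25}. Leaving a short intermediate range to an $L^1$ estimate is a familiar device for singular maximal functions; compare \cite{STW04}.

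The second step is the main point. Instead of estimating the remaining radii one at a time, we enlarge their level sets, and find that the enlarged sets fit inside different level sets of \emph{one} ball average of larger radius. The cost is governed by how fast finite sets expand, and this is where the difference $2b-d$ appears. In examples the expansion can often be computed directly. In this way we obtain weak type $(1,1)$ for lattices and Bruhat--Tits buildings (Theorem \ref{lattices}), and for products of hyperbolic groups (Theorem \ref{products}).

We write $u\lesssim v$ when $u\le Cv$ with $C$ depending only on the constants in the hypotheses, and $u\asymp v$ when $u\lesssim v\lesssim u$.

\section{Rapid decay and expansion of finite sets}

It is convenient to work with balls, and with general spaces $(X,D)$. For $T\subset X$ let $B_s(T)=\bigcup_{x\in T}B_s(x)$.

\begin{definition}\label{conditions}
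\begin{enumerate}
\item $X$ has \emph{regular growth} if $\abs{B_r(x)}\asymp V(r)=a(r)q^r$ for all $x\in X$ and $r\ge1$, where $q>1$ and $a$ is positive, non-decreasing and satisfies $a(2r)\lesssim a(r)$.
\item Such a space has \emph{rapid decay of ball correlations} with parameter $b\ge0$ if, for all $n\in\NN$ and all finite $E,F\subset X$,
\begin{equation}\label{RD}
\abs{\set{(x,y)\in E\times F\,;\,D(x,y)<n}}\lesssim n^b\sqrt{\abs E\abs F V(n)}.
\end{equation}
\item It has \emph{expansion with defect $\alpha\ge0$} if, for all $s\in\NN$ and all finite $T\subset X$,
\begin{equation}\label{expansion}
\abs{B_s(T)}\gtrsim s^{-\alpha}q^s\abs T.
\end{equation}
\end{enumerate}
\end{definition}

Regular growth gives
\begin{equation}\label{V}
\sum_{n\in\NN\,;\,V(n)<t}V(n)\lesssim t\quad(t>0),\qquad\qquad V(M)\asymp q^{M-n}V(n)\quad(n\le M\le3n).
\end{equation}
We will use the averages
\[
\cA_nf(x)=\frac1{V(n)}\sum_{y\in B_n(x)}f(y),\qquad n\in\NN.
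\]
They satisfy $\norm{\cA_nf}_1\lesssim\norm f_1$ and $\cM f\lesssim\sup_n\cA_n\abs f$.

\begin{prop}\label{shells}
A pair $(\Gamma,\cG)$ satisfies \eqref{shell-growth} and \eqref{shell-cor} if and only if it has regular growth with $V(r)=r^dq^r$ and satisfies \eqref{RD} with the same $b$.
\end{prop}

\begin{proof}
Fix a large width $L\ge1$. The ball $B_r$ is covered by $B_1$ and the shells $SS_j$ with $j\in\NN$, $j<r$. Summing \eqref{shell-growth} and \eqref{shell-cor} over $j$ gives the upper bound on $\abs{B_r}$ and \eqref{RD}, since both sums are dominated by their last terms. Here $B_1$ contributes at most $\abs{B_1}\min(\abs E,\abs F)$ pairs. The lower bound follows from $B_r\supset SS_{r-L}$ for $r\ge L+1$.

Conversely, $SS_r=B_{r+L}\setminus B_r$. Thus $\abs{SS_r}\ge(C^{-1}q^L-C)V(r)$, which gives \eqref{shell-growth} for large $L$. Then \eqref{shell-cor} follows from \eqref{RD} with $n=\lceil r+L\rceil$.
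\end{proof}

The next argument is the usual passage from edge counts to vertex expansion; compare \cite{Ta84}.

\begin{prop}\label{RD-expansion}
Suppose that $X$ has regular growth with $V(r)=r^dq^r$ and satisfies \eqref{RD}. Then $2b\ge d$, and $X$ has expansion with defect $2b-d$.
\end{prop}

\begin{proof}
Apply \eqref{RD} with $n=s$, $E=T$ and $F=B_s(T)$. The left side is $\asymp\abs TV(s)$, so
\[
\abs{B_s(T)}\gtrsim s^{-2b}V(s)\abs T=s^{d-2b}q^s\abs T.
\]
For $T=B_s(x)$ we also have $\abs{B_s(T)}\le\abs{B_{2s}(x)}\lesssim q^s\abs T$. Hence $s^{d-2b}$ is bounded.
\end{proof}

\section{Distributional inequality for an interval of radii}

Chebyshev's inequality bounds the total size of the level sets of $h$ averages by a multiple of $h\norm f_1$. Expansion replaces $h$ by $\Theta_\alpha(h)$.

\begin{prop}\label{window}
Suppose that $X$ has regular growth and expansion with defect $\alpha$. For all integers $1\le h\le N$ and all non-negative $f\in\ell^1(X)$,
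\[
\sum_{N\le n<N+h}\abs{\set{\cA_nf>1}}\lesssim\Theta_\alpha(h)\norm f_1.
\]
\end{prop}

\begin{proof}
Let $I=[N,N+h)\cap\NN$ and $E_n=\set{\cA_nf>1}$. These sets are finite. Fix an integer $M$ with $N<M\le N+2h$, and put
\[
u(y)=\sum_{z\in B_M(y)}f(z),\qquad\text{so that}\qquad\norm u_1\lesssim V(M)\norm f_1.
\]
Let $n\in I$ with $n<M$. If $x\in E_n$ and $y\in B_{M-n}(x)$, then $B_M(y)\supset B_n(x)$, and so $u(y)>V(n)$. That is,
\[
B_{M-n}(E_n)\subset\set{u>V(n)}.
\]
The heights $V(n)$ increase geometrically, so by the first estimate in \eqref{V},
\[
\sum_{n\in I,\ n<M}V(n)\abs{B_{M-n}(E_n)}\le\sum_{y\in X}\ \sum_{n\,;\,V(n)<u(y)}V(n)\lesssim\norm u_1\lesssim V(M)\norm f_1.
\]
Since $M\le3n$, expansion and the second estimate in \eqref{V} give
\[
V(n)\abs{B_{M-n}(E_n)}\gtrsim V(M)(M-n)^{-\alpha}\abs{E_n}.
\]
Therefore
\begin{equation}\label{one-M}
\sum_{n\in I,\ n<M}(M-n)^{-\alpha}\abs{E_n}\lesssim\norm f_1.
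\end{equation}
Now sum \eqref{one-M} over the $2h$ values of $M$. For each $n\in I$, the difference $M-n$ takes all the values $1,\dots,h$. Hence
\[
\Big(\sum_{s=1}^hs^{-\alpha}\Big)\sum_{n\in I}\abs{E_n}\lesssim h\norm f_1.\qedhere
\]
\end{proof}

\begin{remark}
If $a$ is bounded, then $V(M)\asymp q^{M-n}V(n)$ for all $M\ge n$, and \eqref{one-M} holds with $I=[1,M)$ for every $M$. So purely exponential growth and expansion with defect $0$ imply weak type $(1,1)$, without appeal to \eqref{RD}.
\end{remark}

\section{Proof of the maximal inequality for ball averages}

\subsection{Reduction to short intervals of radii}
Write $\lg n=\lceil\log_2(n+1)\rceil$, so that $1\le\lg n\le n$ for $n\in\NN$.

\begin{prop}\label{gluing}
Suppose that $X$ has regular growth and satisfies \eqref{RD} for some $b$. Let $W:\NN\to[1,\infty)$ be non-decreasing, and suppose that
\begin{equation}\label{W}
\Big|\Big\{\max_{N\le n<N+h}\cA_ng>1\Big\}\Big|\le W(h)\norm g_1
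\end{equation}
for all integers $1\le h\le N$ and all finitely supported $g\ge0$. Then there is an integer $C_1$, independent of $W$, such that for all finitely supported $f\ge0$ and all $R\in\NN$,
\begin{align}
\Big|\Big\{\sup_{n}\cA_nf>1\Big\}\Big|&\le C_1\sum_{x\,;\,f(x)>0}f(x)\,W\big(C_1\llog(f(x))\big),\label{glue-1}\\
\Big|\Big\{\max_{n\le R}\cA_nf>1\Big\}\Big|&\le C_1W(\lg R)\norm f_1.\label{glue-2}
\end{align}
\end{prop}

\begin{proof}
Put $\kappa=2b+2$ and $\tau_n=n^{-\kappa}V(n)$. For each $n$ write $f=f_n^-+f_n^0+f_n^+$, where the three terms are the restrictions of $f$ to the sets
\[
\set{f\le\tau_n},\qquad\set{\tau_n<f\le V(n)},\qquad\set{f>V(n)}.
\]
If $\cA_nf(x)>1$, then $\cA_nf_n^+(x)>0$, or $\cA_nf_n^-(x)>\frac12$, or $\cA_nf_n^0(x)>\frac12$.

\smallskip
\emph{Large values.} The support of $\cA_nf_n^+$ is the union of the balls $B_n(y)$ with $f(y)>V(n)$. By \eqref{V},
\[
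\sum_n\abs{\set{\cA_nf_n^+>0}}\lesssim\sum_y\ \sum_{n\,;\,V(n)<f(y)}V(n)\lesssim\norm f_1.
\]

\emph{Small values.} Fix $n$. Let $E=\set{\cA_nf_n^->\frac12}$, and let $F_j=\set{2^{j-1}<f_n^-\le2^j}$ for $j\in\ZZ$. The set $F_j$ is empty unless $2^j<2\tau_n$. By \eqref{RD} and the Cauchy--Schwarz inequality,
\[
V(n)\abs E\lesssim n^b\sqrt{\abs EV(n)}\sum_j2^j\sqrt{\abs{F_j}}
\le n^b\sqrt{\abs EV(n)}\,\Big(\sum_{2^j<2\tau_n}2^j\Big)^{1/2}\Big(\sum_j2^j\abs{F_j}\Big)^{1/2}.
\]
Thus $\abs E\lesssim n^{2b}\tau_nV(n)^{-1}\norm f_1=n^{-2}\norm f_1$, which is summable over $n$.

\smallskip
\emph{Intermediate values.} Partition $\NN$ into consecutive intervals $I_j=[n_j,n_{j+1})$, where $n_1=1$ and $n_{j+1}=n_j+\lg n_j$. For $t>0$ let
\[
J(t)=\set{n\in\NN\,;\,\tau_n<t\le V(n)}.
\]
Since $\tau_n\gtrsim q^{n/2}$, each $n\in J(t)$ satisfies $n\lesssim\log(e+t)$. Consequently
\begin{equation}\label{length}
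\lg n_j\lesssim\llog(t)\qquad\text{whenever }I_j\cap J(t)\ne\emptyset.
\end{equation}
If $n$ is the least element of $J(t)$ and $n+k\in J(t)$, then
\[
q^k\le\frac{V(n+k)}{V(n)}\le(n+k)^\kappa\le n^\kappa(1+k)^\kappa,
\]
so $k\lesssim\lg n$. Every interval $I_j$ starting after $n$ has length at least $\lg n$. It follows that $J(t)$ meets a bounded number of the intervals, uniformly in $t$.

Let $g_j$ be the restriction of $f$ to the set of $x$ such that $J(f(x))$ meets $I_j$. Then $f_n^0\le g_j$ for all $n\in I_j$, and $\sum_jg_j\lesssim f$. By \eqref{W},
\[
\Big|\Big\{\max_{n\in I_j}\cA_nf_n^0>\tfrac12\Big\}\Big|\le2W(\lg n_j)\norm{g_j}_1.
\]
Summing over all $j$ and using \eqref{length} gives \eqref{glue-1}. Summing over those $j$ with $n_j\le R$ gives \eqref{glue-2}.
\end{proof}

\subsection{Weak-type maximal inequalities}

\begin{thm}[Expansion criterion]\label{criterion}
Suppose that $X$ has regular growth, rapid decay of ball correlations with some parameter, and expansion with defect $\alpha$. Then $\cM$ is of weak type $\Phi_\alpha$. In particular, if $\alpha=0$ then $\cM$ is of weak type $(1,1)$.
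\end{thm}

\begin{proof}
By Proposition \ref{window}, \eqref{W} holds with $W=C\Theta_\alpha$. Given $f$ and $\eta$, let $f'$ be the restriction of $\abs f$ to $\set{\abs f>\eta/2}$. We may assume that the right side of \eqref{weak} is finite, so that $f'$ is finitely supported. We have
\[
\cM f\le\frac\eta2+\cM f'\le\frac\eta2+C_0\sup_n\cA_nf'.
\]
Apply \eqref{glue-1} to $2C_0f'/\eta$. Since $\llog(2C_0t)\lesssim\llog(t)$ and $\Theta_\alpha(mh)\le m\Theta_\alpha(h)$, this gives \eqref{weak} with $\Phi=\Phi_\alpha$.
\end{proof}

\begin{thm}[Main Theorem I: the maximal inequality]\label{main}
Let $(\Gamma,\cG)$ have almost exact polynomial-exponential growth with parameters $(d,q)$, and rapid decay of spherical shell correlations with parameter $b$. Then $\alpha=2b-d\ge0$, and $\cM$ is of weak type $\Phi_\alpha$. In particular, $\cM$ is of weak type $(1,1)$ if $2b=d$.
\end{thm}

\begin{proof}
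Combine Propositions \ref{shells} and \ref{RD-expansion} with Theorem \ref{criterion}.
\end{proof}

\section{Optimality for all values of the parameters}

The function $f=t1_{\set e}$ satisfies $\abs{\set{\cM f>1}}\gtrsim t$ for large $t$, so nothing better than $\Phi_0$ is ever possible. We now treat $\alpha>0$.

\begin{thm}[Main Theorem II: optimality]\label{sharp}
Let $d\ge0$ and $b>d/2$, and put $\alpha=2b-d$. Let $\Phi$ be any function with
\[
\liminf_{t\to\infty}\frac{\Phi(t)}{\Phi_\alpha(t)}=0.
\]
Then there is an integer-valued length function on $\Gamma=\FF_2\times\ZZ^2$ which satisfies \eqref{shell-growth} with parameters $(d,3)$ and \eqref{shell-cor} with parameter $b$, and for which $\cM$ is not of weak type $\Phi$.
\end{thm}

The balls will consist mainly of a ball in $\FF_2$ times a square in $\ZZ^2$. At certain runs of consecutive radii we add pieces in which the square is replaced by a rectangle, whose width triples at each step while its area stays fixed. Each piece produces a new level set. Its share of the ball $s$ steps later is smaller by a factor of about $s^{-\alpha}$, and this keeps the growth regular.

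In this section $\log$ means $\log_3$, and all constants depend only on $b$ and $d$.

\subsection{Boxes}
We use the following estimates for a word metric on a non-elementary hyperbolic group, with spheres $S_n$ and growth rate $q$:
\begin{equation}\label{hyp}
\abs{S_n}\asymp q^n,\qquad\abs{\set{(x,y)\in E\times F\,;\,x^{-1}y\in S_n}}\lesssim q^{n/2}\sqrt{\abs E\abs F}.
\end{equation}
The first is due to Coornaert \cite{Co93}. The second is \cite[Props.~19, 20]{FN25}, and goes back to \cite[Lemma 5.1]{NT10} for trees. For the standard word length $\abs g$ on $\FF_2$ we have $q=3$.

For $t\in\RR$ and $u,v\ge1$ define the box
\[
[t;u,v]=\set{(g,z_1,z_2)\in\Gamma\,;\,\abs g\le t,\ \abs{z_1}\le u,\ \abs{z_2}\le v}.
\]
Boxes are symmetric, and $[t;u,v]\,[t';u',v']\subset[t+t';u+u',v+v']$. For a finite set $Y\subset\Gamma$, let $\corr(Y)$ be the least constant such that
\[
\abs{\set{(x,y)\in E\times F\,;\,x^{-1}y\in Y}}\le\corr(Y)\sqrt{\abs E\abs F}
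\]
for all finite $E,F\subset\Gamma$. This quantity is monotone and subadditive in $Y$. We have
\begin{equation}\label{box}
\abs{[t;u,v]}\lesssim3^tuv,\qquad\corr([t;u,v])\lesssim3^{t/2}uv,
\end{equation}
and the first estimate is two-sided if $t\ge0$. To see the second, let $E_z,F_z\subset\FF_2$ be the slices of $E,F$ over $z\in\ZZ^2$. For each of the $O(uv)$ possible increments $z'\in\ZZ^2$, \eqref{hyp} bounds the number of pairs by a multiple of
\[
3^{t/2}\sum_z\sqrt{\abs{E_z}\abs{F_{z+z'}}}\le3^{t/2}\sqrt{\abs E\abs F}.
\]

\subsection{The length function}
Put $\epsilon=\alpha/12$ and $\alpha'=\alpha-2\epsilon=5\alpha/6$. Note that $\epsilon\le b/6$. Let $N_1<N_2<\cdots$ be integers, and set
\[
h_i=\lfloor\epsilon\log N_i\rfloor,\qquad p_i=\Big(\sum_{s=1}^{h_i}s^{-\alpha}\Big)^{-1}\in[1/h_i,1].
\]
We require that $N_1$ be large in terms of $b$ and $d$, and that
\begin{equation}\label{sparse}
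N_{i+1}>2N_i,\qquad\text{and, if $\alpha<1$,}\qquad\sum_{j<i}N_j\le h_i^{1-\alpha}.
\end{equation}
Every sequence tending to infinity has a subsequence with these properties.

We use two kinds of boxes, called \emph{blocks}. For $n\in\NN$, the \emph{square block} of cost $n$ is
\[
P_n=[\,n-\alpha\log n;\ n^b,\ n^b\,].
\]
For $n=N_i+k$ with $0\le k<h_i$, the \emph{thin block} of cost $n$ is
\[
Q_n=[\,n-\alpha'\log n;\ u_n,\ v_n\,],\qquad u_n=3^kN_i^{b-\epsilon},\qquad v_n=p_i3^{-k}N_i^{b-\epsilon}.
\]
Since $3^k\le N_i^\epsilon$ and $b-2\epsilon\ge2b/3$, we have
\begin{equation}\label{sides}
(2N_i)^{b/2}\le v_n\le u_n\le N_i^b.
\end{equation}
In particular, every block of cost $n$ has both side parameters at most $n^b$.

Let $\Sigma_{n,m}$ be the union of all products of $m$ blocks with total cost $n$, with $\Sigma_{0,0}=\set e$. Define
\[
\cG(\gamma)=\min\set{n+m\,;\,\gamma\in\Sigma_{n,m}}.
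\]
This function is finite because $P_1$ generates $\Gamma$. It is symmetric, subadditive and proper.

\begin{prop}\label{example}
The pair $(\Gamma,\cG)$ has regular growth with $V(r)=r^d3^r$, and satisfies \eqref{RD} with parameter $b$. The constants do not depend on the sequence $(N_i)$.
\end{prop}

\begin{proof}
We will show that for $n,m\ge1$,
\begin{equation}\label{Sigma}
\abs{\Sigma_{n,m}}\lesssim m^{2\alpha+2}V(n),\qquad\corr(\Sigma_{n,m})\lesssim m^{\alpha+2}n^b\sqrt{V(n)}.
\end{equation}
The ball $B_r$ is the union of the sets $\Sigma_{n,m}$ with $n<r-m$. Summing \eqref{Sigma} over $n$ produces factors $3^{-m}$ and $3^{-m/2}$, which make the sums over $m$ converge. This gives $\abs{B_r}\lesssim V(r)$ and \eqref{RD}. The lower bound on $\abs{B_r}$ follows from $P_n\subset B_{n+2}$ and $\abs{P_n}\asymp V(n)$ for large $n$.

\smallskip
\emph{Step 1: deficits.} Call $\alpha\log n$ the \emph{deficit} of $P_n$, and $\alpha'\log n$ the deficit of $Q_n$. Let $\Pi$ be a product of $m$ blocks with total cost $n$ and total deficit $\Delta$. The $\FF_2$-coordinate of any element of $\Pi$ has length at most $n-\Delta$. Some block has cost at least $n/m$, so in all cases
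\begin{equation}\label{def-1}
\Delta\ge\alpha'\log(n/m).
\end{equation}
Call $\Pi$ \emph{exceptional} if one of its factors is a thin block $Q_\nu$ with $n-\nu<\sqrt\nu$. We claim that
\begin{equation}\label{def-2}
\Delta\ge\alpha\log n-2\alpha\log m\qquad\text{if $\Pi$ is not exceptional.}
\end{equation}
Indeed, take a factor of largest cost $\nu\ge n/m$. If it is square, the claim is clear. If it is thin, then $n-\nu\ge\sqrt\nu$, so another factor has cost at least $\sqrt\nu/m$. Then
\[
\Delta\ge\alpha'\big(\tfrac32\log\nu-\log m\big)\ge\alpha\log\nu-\alpha\log m,
\]
and the claim follows again.

The total cost of an exceptional product lies in one of the disjoint intervals $Z_i=[N_i,N_i+3\sqrt{N_i}]$. Put $w(0)=1$. For $s\in\NN$, put $w(s)=s^{-\alpha'}$ if $s\in\bigcup_iZ_i$, and $w(s)=s^{-\alpha}$ otherwise. By \eqref{def-1} and \eqref{def-2}, the deficit $\Delta$ of any product of at most $m$ blocks with total cost $s$ satisfies
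\begin{equation}\label{def-3}
3^{-\Delta}\le m^{2\alpha}w(s).
\end{equation}

\emph{Step 2: non-exceptional products.} By \eqref{def-2}, all the non-exceptional products in $\Sigma_{n,m}$ lie in the single box
\[
[\,n-\alpha\log n+2\alpha\log m;\ mn^b,\ mn^b\,].
\]
Since $2b-\alpha=d$, this box satisfies both bounds in \eqref{Sigma}, by \eqref{box}.

\smallskip
\emph{Step 3: exceptional products.} Suppose that $n\in Z_i$, and that $\Pi$ is exceptional with thin factor $Q_\nu$, where $N_i\le\nu<N_i+h_i$. The other factors have total cost $s=n-\nu<\sqrt{2N_i}$. By \eqref{sides}, their side parameters are at most $v_\nu$. Applying \eqref{def-3} to these factors, we find that $\Pi$ lies in
\[
Y_\nu=[\,n-\alpha'\log\nu+\log w(n-\nu)+2\alpha\log m;\ mu_\nu,\ mv_\nu\,].
\]
We have $u_\nu v_\nu=p_iN_i^{2b-2\epsilon}$ and $2b-2\epsilon-\alpha'=d$. So \eqref{box} gives
\[
\abs{Y_\nu}\lesssim m^{2\alpha+2}V(n)\,p_i\,w(n-\nu),\qquad
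\corr(Y_\nu)\lesssim m^{\alpha+2}n^b\sqrt{V(n)}\,N_i^{-\epsilon}.
\]
There are at most $h_i\le N_i^\epsilon$ values of $\nu$, so the second bound sums as required. For the first, note that the numbers $n-\nu$ are distinct integers in $[0,N_i)$. Hence
\[
\sum_\nu w(n-\nu)\le1+\sum_{s=1}^{h_i}s^{-\alpha}+4\sum_{j<i}N_j^{1/2-\alpha'}.
\]
If $\alpha\ge1$, the last sum is bounded, because $\alpha'\ge5/6$ and $N_j$ grows geometrically. If $\alpha<1$, it is at most $h_i^{1-\alpha}\le1/p_i$, by \eqref{sparse}. In both cases $p_i\sum_\nu w(n-\nu)\lesssim1$. This proves \eqref{Sigma}.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{sharp}]
By Propositions \ref{example} and \ref{shells}, each of the length functions above satisfies \eqref{shell-growth} and \eqref{shell-cor}. Fix $i$, and write $N,h,p$ for $N_i,h_i,p_i$. Let $R=\lceil N^b\rceil$, and consider the segment
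\[
T=\set{(e,z_1,0)\,;\,\abs{z_1}\le2R}.
\]
For $n=N+k$ with $0\le k<h$, put
\[
E_n=\set{(g,z_1,z_2)\,;\,\abs g=\lfloor n-\alpha'\log n\rfloor,\ \abs{z_1}\le R,\ \abs{z_2}\le v_n}.
\]
If $x=(g,z_1,z_2)\in E_n$, then $xQ_n$ contains every point $(e,z_1',0)$ with $\abs{z_1'-z_1}\le u_n$. There are at least $u_n$ such points, and they all lie in $T$ because $u_n\le R$. Since $Q_n\subset B_{n+2}$,
\[
\cM1_T(x)\ge\frac{u_n}{\abs{B_{n+2}}}\gtrsim\frac{3^kN^{b-\epsilon}}{3^{N+k}N^d}.
\]
Thus there is a constant $C_0=C_0(b,d)$ such that $\cM(\lambda1_T)>1$ on every $E_n$ as soon as
\[
\lambda\ge\lambda(N):=C_0\,3^NN^{d-b+\epsilon}.
\]
Using $b-\epsilon-\alpha'=d-b+\epsilon$, we also have
\[
\abs{E_n}\gtrsim3^{N+k}N^{-\alpha'}\cdot\abs T\cdot p\,3^{-k}N^{b-\epsilon}\asymp p\,\lambda(N)\abs T.
\]
The number $n-\alpha'\log n$ increases by at least $\frac12$ at each step, so no point belongs to more than two of the sets $E_n$. As $hp=\Theta_\alpha(h)$, it follows that
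\begin{equation}\label{lower}
\abs{\set{\cM(\lambda1_T)>1}}\gtrsim\Theta_\alpha(h)\,\lambda(N)\abs T\qquad\text{for }\lambda\ge\lambda(N).
\end{equation}

Now choose $\lambda_i\to\infty$ with $\Phi(\lambda_i)/\Phi_\alpha(\lambda_i)\to0$. Let $N_i$ be the largest integer with $\lambda(N_i)\le\lambda_i$. Passing to a subsequence, we may assume that $N_1$ is large and that \eqref{sparse} holds. Let $\cG$ be the resulting length function, and let $T_i$ be the segment associated with $N_i$. We have $\lambda_i\asymp\lambda(N_i)$ and $h_i\asymp\llog(\lambda_i)$. So \eqref{lower} gives
\[
\abs{\set{\cM(\lambda_i1_{T_i})>1}}\gtrsim\Phi_\alpha(\lambda_i)\abs{T_i}.
\]
Weak type $\Phi$ would bound the left side by $C\Phi(\lambda_i)\abs{T_i}$, which is impossible for large $i$.
\end{proof}

\section{Word metrics}

The examples above include $d=0$ and $b>\frac12$, where $L\log\log L$ cannot be improved. For word metrics with the same parameters much more is true. The reason is that an interval of radii can be moved back to the origin, so that Proposition \ref{gluing} can be iterated.

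\begin{thm}[Main Theorem III: word metrics]\label{word}
Let $\cG$ be the word length of a finite symmetric generating set of $\Gamma$. Suppose that \eqref{shell-growth} holds with $d=0$, and that \eqref{shell-cor} holds for some $b$. Then $\cM$ is of weak type $tA^{\log^*t}$ for some constant $A\ge1$. In particular, it is of weak type $L\log\cdots\log L$ with any fixed number of logarithms.
\end{thm}

\begin{proof}
Here $V(n)=q^n$. For real $R\ge1$, let $\Lambda(R)$ be the least constant such that
\[
\Big|\Big\{\max_{n\le R}\cA_ng>1\Big\}\Big|\le\Lambda(R)\norm g_1
\]
for all finitely supported $g\ge0$. This function is positive and non-decreasing, and $\Lambda(R)\lesssim R$.

Let $N\ge1$ and $k\ge0$ be integers. If $D(x,y)\le N+k-1$, then a geodesic from $x$ to $y$ contains a point $z$ with $D(x,z)\le k$ and $D(z,y)\le N-1$. Hence
\[
\cA_{N+k}\,g\le q\,\cA_{k+1}(\cA_Ng)\qquad(g\ge0).
\]
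Since $\norm{\cA_Ng}_1\lesssim\norm g_1$, condition \eqref{W} holds with $W=C_2\Lambda$ for a suitable constant $C_2\ge1$. Then \eqref{glue-2} yields the recursion
\[
\Lambda(R)\le C_1C_2\,\Lambda(\lg R)\qquad(R\in\NN).
\]
For large $R$ we have $\lg\lg R\le\log R$. Applying the recursion twice gives $\Lambda(R)\le A\Lambda(\log R)$ for large $R$, with $A=(C_1C_2)^2$. Therefore $\Lambda(R)\lesssim A^{\log^*R}$.

Insert $W=C_2\Lambda$ in \eqref{glue-1}, and truncate $f$ as in the proof of Theorem \ref{criterion}. Since $C_1\llog(2C_0t)\le t$ for large $t$, the result follows.
\end{proof}

\section{Weak-type $(1,1)$ inequality for lattice subgroups}

In Theorem \ref{criterion} the decay parameter affects only the constant. So we obtain weak type $(1,1)$ whenever expansion with defect $0$ can be verified directly.

\subsection{Growth of balls defined by a norm}
Let $\fc\subset\RR^k$ be a closed convex cone with non-empty interior, and let $\norm\cdot$ be a norm on $\RR^k$. Let $\theta$ be a linear form which is positive at some point of $\fc$. Let $\delta>0$ be the maximum of $\theta$ on $\set{H\in\fc\,;\,\norm H\le1}$, attained at $H_0$.

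\begin{lem}\label{cone}
Write
\[
V(r)=\int_{H\in\fc,\ \norm H\le r}e^{\theta(H)}\,dH=a(r)e^{\delta r}.
\]
Then $a$ is non-decreasing, and $a(2r)\le2^ka(r)$.
\end{lem}

\begin{proof}
Translation by $sH_0$ gives $V(r+s)\ge e^{\delta s}V(r)$. Dilation by $2$ gives
\[
a(2r)=2^k\int_{H\in\fc,\ \norm H\le r}e^{2(\theta(H)-\delta r)}\,dH\le2^ka(r),
\]
because $\theta(H)\le\delta r$ on the domain of integration.
\end{proof}

\subsection{Semisimple groups over local fields}
Let $G$ be a non-compact finite product of groups of the following two kinds: connected semisimple Lie groups with finite center, and groups of rational points of connected semisimple algebraic groups over non-Archimedean local fields. Let $m$ be a Haar measure. Let $K$ be a maximal compact subgroup, special in the non-Archimedean factors, and let $P$ be a minimal parabolic subgroup. Let $H:G\to\fc\subset\RR^k$ be the Cartan projection to the closed positive Weyl chamber, and let $\theta=2\rho$. Fix any norm on $\RR^k$.

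We need three standard facts. See \cite[\S\S2.2, 2.4, 4.6]{GV88} for Lie groups, and \cite[\S\S I.1, II.1]{Wa03} for the other factors.
\begin{enumerate}
\item[(S1)] For each sufficiently large $c$, we have $m\set{g\,;\,\norm{H(g)-H_1}\le c}\asymp e^{\theta(H_1)}$, uniformly in $H_1\in\fc$.
\item[(S2)] $G=PK$, and $m$ is the image of $m_P\times m_K$, where $m_P$ is a left Haar measure on $P$ and $m_K$ is the Haar probability measure on $K$. Each double coset $KgK$ contains an element $z\in P$ at which the modular function of $P$ equals $e^{\pm\theta(H(g))}$.
\item[(S3)] The Harish-Chandra function $\Xi$ is a positive symmetric spherical function, and $\Xi(g)\lesssim(1+\norm{H(g)})^Ce^{-\theta(H(g))/2}$.
\end{enumerate}

\begin{thm}[Lattices and buildings]\label{lattices}
Let $\cG$ be a length function on $G$ such that $\cG(g)-\norm{H(g)}$ is bounded. For every lattice $\Gamma\subset G$, the maximal operator of $(\Gamma,\cG|_\Gamma)$ is of weak type $(1,1)$. When $G$ has only non-Archimedean factors, the same holds on the vertex set of its Bruhat--Tits building, with the Euclidean distance.
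\end{thm}

The theorem applies to the displacement of a base point in the associated product of symmetric spaces and buildings, with any $\ell^p$ combination of the distances in the factors. For Lie groups it also applies to $\log\max(\norm{\pi(g)},\norm{\pi(g^{-1})})$, where $\pi$ is a linear representation with finite kernel and the norm is an operator norm.

For the Riemannian distance in the real case, \cite[Thm.~15]{FN25} gives weak type $L(\log L)^c$ with $c>0$. In that case our conclusion can also be deduced from \cite{Str81} by Step 3 below. The use of $P$ in Step 1 is in the spirit of Str\"omberg's proof.

\begin{proof}
Let $\tilde B_r=\set{g\,;\,\norm{H(g)}<r}$, and let $V$ be as in Lemma \ref{cone}, so that $q=e^\delta$. Since $\cG$ is a length function, inverting $\tilde B_r$ or multiplying it on either side by a fixed compact set increases its radius by a bounded amount. We write $c$ for such bounded quantities. In what follows $r$ and $s$ are large, since the required estimates are trivial for bounded radii.

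\smallskip
\emph{Step 1: estimates on $G$.} By (S1), $m(\tilde B_r)\asymp V(r)$. The set $\tilde B_r$ is bi-$K$-invariant, so $\Xi$ is an eigenfunction of convolution with $1_{\tilde B_r}$ and of its adjoint. By Schur's test, (S1) and (S3), the norm of this convolution on $L^2(G)$ is at most
\begin{equation}\label{G-RD}
\int_{\tilde B_r}\Xi\,dm\le m(\tilde B_r)^{1/2}\Big(\int_{\tilde B_r}\Xi^2\,dm\Big)^{1/2}\lesssim r^{C'}\sqrt{V(r)}.
\end{equation}
We claim that for every compact $Y\subset G$,
\begin{equation}\label{G-exp}
m(Y\tilde B_s)\gtrsim e^{\delta s}m(Y).
\end{equation}
We may assume that $Y=YK$, and then $m(Y)=m_P(Y\cap P)$. By (S1) there is an element $g$ with $H(g)$ at bounded distance from $sH_0$. Take $z\in KgK\cap P$ as in (S2). Right multiplication by one of $z^{\pm1}$ multiplies $m_P$ by $e^{\theta(H(g))}\asymp e^{\delta s}$. Both $z$ and $z^{-1}$ lie in $\tilde B_{s+c}$. So the right-$K$-invariant set $Y\tilde B_{s+c}$ contains $(Y\cap P)z^{\pm1}$, and \eqref{G-exp} follows.

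\smallskip
\emph{Step 2: a net.} Let $U$ be a compact symmetric neighborhood of $e$. Let $X\subset G$ be a maximal set such that the translates $xU$, $x\in X$, are disjoint. Then $G=XU^2$. Give $X$ the distance $D(x,y)=\cG(x^{-1}y)$. For $x\in X$ and finite $T\subset X$,
\[
B_r(x)U\subset x\tilde B_{r+c},\qquad x\tilde B_{r-c}\subset B_r(x)U^2,\qquad TU\tilde B_{s-c}\subset B_s(T)U^2.
\]
The first two inclusions give regular growth. The third, together with \eqref{G-exp}, gives expansion with defect $0$. If $D(x,y)<n$, then $(xU)^{-1}(yU)\subset\tilde B_{n+c}$. So \eqref{RD} follows by applying \eqref{G-RD} to the indicator functions of $EU$ and $FU$. By Theorem \ref{criterion}, the maximal operator $\cM_X$ is of weak type $(1,1)$.

\smallskip
\emph{Step 3: comparison.} Let $(X',D')$ be a space whose balls satisfy $\abs{B'_r(y)}\gtrsim V(r)$ for $r\ge1$. Suppose that $\iota:X'\to X$ has fibers of bounded size, and that $D(\iota y,\iota y')\le D'(y,y')+c$. Let $\iota_*\abs f$ be the function on $X$ obtained by summing $\abs f$ over the fibers. Then
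\[
\cM_{X'}f(y)\lesssim\cM_X(\iota_*\abs f)(\iota y),
\]
and hence $\cM_{X'}$ is of weak type $(1,1)$.

For the building, let $o$ be the vertex fixed by $K$, and let $\cG(g)$ be the distance from $o$ to $go$. The map $x\mapsto xo$ from $X$ to the vertex set preserves distances, has fibers of bounded size, and has coarsely dense image. The building is uniformly locally finite, so a coarse inverse $\iota$ has the required properties.

For a lattice, choose $\iota(\gamma)\in X$ with $\gamma\in\iota(\gamma)U^2$. The fibers have size at most $\abs{\Gamma\cap U^4}$. It remains to bound the balls of $\Gamma$ from below. Choose a compact set $Q\subset G$ whose image $\Omega$ in $\Gamma\backslash G$ has at least $\frac34$ of the invariant probability measure. For every $g$, the set $\Omega\cap\Omega g^{-1}$ has measure at least $\frac12$. Integrating over $g\in\tilde B_r$, we find $y\in Q$ with
\[
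m\{g\in\tilde B_r\,;\,yg\in\Gamma Q\}\ge\tfrac12m(\tilde B_r).
\]
The set on the left is covered by the sets $y^{-1}\gamma Q$ with $\gamma\in\Gamma\cap Q\tilde B_rQ^{-1}$. Hence $\abs{\Gamma\cap\tilde B_{r+c}}\gtrsim V(r)$, as required.
\end{proof}

\section{Products}

\subsection{Products of hyperbolic groups}
For the $\ell^1$-product of two hyperbolic groups, \cite[Thm.~35]{FN25} gives weak type $L(\log L)^3$ or $L(\log L)^4$, according to whether the growth rates agree or not.

\begin{thm}[Products]\label{products}
Let $\Gamma_1,\dots,\Gamma_k$ be non-elementary hyperbolic groups with word lengths $\abs\cdot_i$. Let $\norm\cdot$ be a norm on $\RR^k$ which is non-decreasing in each coordinate on $[0,\infty)^k$. Then the maximal operator of $\Gamma_1\times\cdots\times\Gamma_k$, with the length function
\[
\cG(g_1,\dots,g_k)=\norm{(\abs{g_1}_1,\dots,\abs{g_k}_k)},
\]
is of weak type $(1,1)$.
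\end{thm}

\begin{proof}
Let $q_i$ be the growth rate of $\Gamma_i$. Take $\fc=[0,\infty)^k$ and $\theta(\mathbf n)=\sum_in_i\log q_i$. For $\mathbf n\in\fc\cap\ZZ^k$, let $S_{\mathbf n}$ be the product of the spheres of radii $n_1,\dots,n_k$. By \eqref{hyp}, $\abs{S_{\mathbf n}}\asymp e^{\theta(\mathbf n)}$, so Lemma \ref{cone} gives regular growth.

Hyperbolic groups have the rapid decay property \cite{dlH88}: convolution with the indicator function of $S_n$ has norm $\lesssim(1+n)^Cq^{n/2}$ on $\ell^2$. These norms multiply in a direct product, and $B_r$ is a union of $O(r^k)$ sets $S_{\mathbf n}$. This gives \eqref{RD} for some $b$.

Finally, \eqref{hyp} with $E=T$ and $F=TS_n$ shows that $\abs{TS_n}\gtrsim q_i^n\abs T$ for finite $T\subset\Gamma_i$. Applying this in each coset of $\Gamma_1$, then in each coset of $\Gamma_2$, and so on, we obtain $\abs{TS_{\mathbf n}}\gtrsim e^{\theta(\mathbf n)}\abs T$ for every finite subset $T$ of the product. Choosing $\mathbf n$ at bounded distance from $sH_0$ gives expansion with defect $0$. Theorem \ref{criterion} now applies.
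\end{proof}

\subsection{The remaining problem for word metrics}
Theorems \ref{main} and \ref{sharp} settle the optimality problem for general length functions. They do not settle it for word metrics. The examples in Theorem \ref{sharp} are not word metrics, and Theorem \ref{word} shows that the restriction makes a difference. We do not know how to remove the factor $A^{\log^*t}$ from that theorem in general. Its proof also uses $d=0$: when $d>0$, the comparison of $\cA_{N+k}$ with $\cA_{k+1}\cA_N$ loses a factor of order $k^d$.

\begin{question}
Does every word metric satisfying \eqref{shell-growth} and \eqref{shell-cor} satisfy the weak-type $(1,1)$ maximal inequality?
\end{question}

By Theorem \ref{criterion}, the answer is positive for every such metric in which $\abs{TB_s}\gtrsim q^s\abs T$ for all finite sets $T$ and all $s\in\NN$.

\end{document}
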